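\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\chamber}{\overline{\mathfrak{a}_+}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Optimal bounds for Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

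\begin{abstract}
For every reduced root system, we determine the size of the Macdonald polynomials at positive arguments and bound them root by root on the whole complex torus. The estimates are uniform in the weight, in the argument and in $q$.
\end{abstract}

\maketitle

The Macdonald polynomials $P_\lambda(z;q,t)$ are a common deformation of the special functions of spherical harmonic analysis. For $t=q$ they are the characters of compact Lie groups, and for $q=0$ they give the spherical functions of $p$-adic groups. As $q\to1$ they produce the Jacobi polynomials and the hypergeometric functions of Heckman and Opdam and, after a further scaling, the symmetrized Dunkl kernel. In each of these settings one needs bounds which are uniform in both variables up to the walls of the Weyl chamber, for instance in order to estimate heat kernels. For the Dunkl kernel, matching upper and lower bounds were found by Anker and Trojan \cite{AT} for dihedral groups. For Macdonald polynomials it is known that
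\begin{equation}\label{eq:asymp}
e^{-\sprod{\lambda}{z}}P_\lambda(z)\longrightarrow
\bc(z)=\prod_{\alpha\in R^+}
\frac{(t_\alpha e^{-\sprod{\alpha}{z}};q)_\infty}{(e^{-\sprod{\alpha}{z}};q)_\infty}
\end{equation}
when $\Re z$ is in the open chamber and $\lambda$ moves away from all the walls, see \cite{Ru,vD,Ch,St}.

This limit does not describe $P_\lambda$ globally. It ignores weights near the walls, its right hand side blows up when $z$ approaches a wall, and it is taken for fixed $q$. We prove estimates which have none of these restrictions. Put
\[
\eps=1-q,\qquad \kappa_\alpha=\frac{1-t_\alpha}{1-q},\qquad
\|\zeta\|=\min\{1,\dist(\zeta,2\pi\rmi\ZZ)\},\qquad
\varphi_\alpha(n)=n\min\{n,\eps^{-1}\}^{\kappa_\alpha-1},
\]
and
\begin{equation}\label{eq:N}
N(\mu,z)=\prod_{\alpha\in R^+}\varphi_\alpha\big(n_\alpha(\mu,z)\big),\qquad
n_\alpha(\mu,z)=\min\Big\{1+|\sprod{\mu}{\alpha^\vee}|,\ \frac1{\|\sprod{\alpha}{z}\|}\Big\}.
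\end{equation}
We show that, for every dominant weight $\lambda$,
\begin{alignat*}{2}
P_\lambda(z)&\approx e^{\sprod{\lambda}{z}}N(\lambda,z)
&&\text{for all }z\in\chamber,\\
|P_\lambda(z)|&\lesssim\sum_{w\in W}e^{\Re\sprod{w\lambda}{z}}N(w\lambda,z)
\qquad&&\text{for all }z\in\fa_\CC.
\end{alignat*}
The constants depend only on the root system and on a number $K$ such that $K^{-1}\le\kappa_\alpha\le K$. The estimates therefore pass to all the limits mentioned above.

The precise formulation is Theorem \ref{thm:main}, which concludes Section \ref{sec:main}. Section \ref{sec:elements} collects the tools and Section \ref{sec:strategy} outlines the method. In Section \ref{sec:limits} we let $q\to1$ and deduce global estimates for hypergeometric functions and for the Dunkl kernel of any Weyl group.

\subsection*{Statement}
The closest earlier results concern degenerate cases. Graczyk and Sawyer conjectured two-sided bounds for the symmetrized Dunkl kernel and for hypergeometric functions, and proved them in type $A$ \cite{GS1,GS2}. They also treated the Dunkl kernel of type $A_2$ \cite{GS3}. For general root systems, bounds whose constants depend on the spectral parameter are due to Schapira \cite{Sch} and Langen \cite{La}. For $t=q$ and imaginary $z$, our upper bound is the character estimate of Li and Zhang \cite{LZ}. Its counterpart for complex semisimple groups was obtained by Brumley, Marshall, Matz and Peterson \cite{BMMP}, and independently in \cite{LZ}.

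Our starting point is the alcove walk formula of Ram and Yip \cite{RY}. The lower bound adapts the minimum principle of \cite{AT} to a path with increasingly singular directions; such paths also occur in \cite{La}. The upper bound combines expansions along Levi subsystems, induction and the maximum principle, a scheme used for spherical functions in \cite{BMMP}. The main new step is Lemma \ref{lem:series}, which controls the expansion uniformly in $q$.

We consider the polynomials with the same $q$ for all roots. Koornwinder polynomials and non-crystallographic groups are not covered, and no lower bound is claimed for non-real $z$.

\section{Elements of Macdonald theory}\label{sec:elements}

The general references for this section are \cite{M1,M2}. Let $R$ be a reduced crystallographic root system of rank $r$ in a Euclidean space $\fa$. We denote by $R^+$ the positive roots, by $\alpha_i$, $s_i$, $\omega_i$ the simple roots, simple reflections and fundamental weights, by $\fa_+$ the open chamber and by $W$ the Weyl group. We write $\mu_\alpha=\sprod{\mu}{\alpha^\vee}$ and $\mu_i=\mu_{\alpha_i}$, and $e^\mu$ for the function $z\mapsto e^{\sprod{\mu}{z}}$ on $\fa_\CC$. For $w\in W$, the set $\Inv(w)=\{\alpha\in R^+:w\alpha<0\}$ has $\ell(w)$ elements. A subset $I\subset\{1,\dots,r\}$ determines a subsystem $R_I$, its Weyl group $W_I$, and the set $W^I$ of minimal representatives of $W/W_I$. Other objects attached to $R_I$ carry a superscript $I$. The component of a weight orthogonal to the roots only contributes an exponential factor to all our formulas, so we may assume that $R$ spans $\fa$.

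Let $q\in(0,1)$ and let $t_\alpha\in(0,1)$ be $W$-invariant. Throughout we assume that
\begin{equation}\label{eq:K}
K^{-1}\le\kappa_\alpha\le K\qquad\text{for all }\alpha\in R.
\end{equation}
Constants, including those implied by $\lesssim$ and $\approx$, depend only on $R$ and $K$ unless stated otherwise. On $\CC^W$ we use the maximum norm $|\cdot|$, and the same symbol denotes the operator norm.

Let $m_\lambda=\sum_{\mu\in W\lambda}e^\mu$. For a dominant weight $\lambda$, the Macdonald polynomial $P_\lambda$ is the sum of $m_\lambda$ and a linear combination of the $m_\mu$ with $\mu<\lambda$ dominant. It is determined by being orthogonal to these $m_\mu$ for the weight $\Delta=|\bc|^{-2}$ on the compact torus covered by $\rmi\fa$. We regard $e^{-\lambda}P_\lambda$ and $\bc$ as power series in the variables $y_i=e^{-\alpha_i}$. We need \eqref{eq:asymp} in the following weak form, which has a short proof.

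\begin{lemma}\label{lem:limit}
For fixed $q$ and $t$, $e^{-\lambda}P_\lambda\to\bc$ coefficientwise as $\min_i\lambda_i\to\infty$.
\end{lemma}
\begin{proof}
The function $h=1/\bc$ is bounded on the unit polydisc. Hence $g_\lambda=h\,e^{-\lambda}P_\lambda$ belongs to its Hardy space $H^2$, with $g_\lambda(0)=1$ and $\int|g_\lambda|^2=\int|P_\lambda|^2\Delta\le\int|m_\lambda|^2\Delta$, which is bounded. Let $g$ be a weak limit point. By orthogonality, $g\perp hp$ for every polynomial $p(y)$ with $p(0)=0$, and thus for every such $p$ holomorphic near the closed polydisc. Now $h$ is $\prod_{\alpha>0}(1-e^{-\alpha})$ times an invertible function, so $h(y)/h(sy)\to1$ boundedly almost everywhere on the torus as $s\nearrow1$. Therefore $g$ is orthogonal to all nonconstant monomials, and $g=1$.
\end{proof}

We now recall the alcove walk formula. Set
\[
t_w=\prod_{\alpha\in\Inv(w)}t_\alpha,\qquad
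\theta_\beta=\prod_{\alpha\in R^+}t_\alpha^{\sprod{\alpha}{\beta^\vee}/2},
\]
and, for $w\in W$, $\beta\in R^+$ and $j\ge1$,
\[
a_{\beta,j}(w)=\Big(\frac{t_{ws_\beta}}{t_wt_\beta}\Big)^{1/2}\frac{1-t_\beta}{1-q^j\theta_\beta}\times
\begin{cases}1&\text{if }w\beta>0,\\ q^j\theta_\beta&\text{if }w\beta<0.\end{cases}
\]
Let $\gamma$ be a polygonal path from $0$ to $\lambda$ whose velocities lie in $\chamber$. It meets the walls $(\beta,j)=\{\mu:\mu_\beta=j\}$ with $\beta\in R^+$ and $1\le j\le\lambda_\beta$. We assign to each of them the first time when $\gamma$ reaches it, and we order simultaneous walls by translating $\gamma$ by a small generic vector of $\fa_+$.

A \emph{folding} consists of an initial direction in $W$ and a subset of these walls. At each selected wall $(\beta,j)$ the direction is multiplied on the right by $s_\beta$. This fold has weight $a_{\beta,j}(w)$, where $w$ is the new direction. It is called \emph{downward} if $w\beta>0$ and \emph{upward} otherwise. Writing $w(s)$ for the direction at time $s$, define $U_\lambda(z)\in\CC^W$ by
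\begin{equation}\label{eq:U}
U_\lambda(z,w)=\sum_{\substack{\text{foldings with}\\ \text{final direction }w}}
(\text{product of the weights})\ \exp\int\sprod{w(s)\gamma'(s)}{z}\,ds.
\end{equation}
All exponents lie in the convex hull of $W\lambda$ and differ from $\lambda$ by elements of the root lattice. The theorem of Ram and Yip \cite[Theorems 2.2 and 3.1]{RY}, applied to the translation by $-\lambda$, states that
\[
U_\lambda(\cdot,w)=t_w^{-1/2}\,T_wE_{-\lambda}.
\]
Here $E_{-\lambda}$ is the monic nonsymmetric Macdonald polynomial in the variables $X^\mu=e^{-\mu}$, and the $T_w$ are the Demazure--Lusztig operators. Our foldings are the walks of \cite{RY} read backwards, and downward folds are their positive folds. Standard properties of $E_{-\lambda}$ and $T_w$ (see \cite[Chapters 4 and 5]{M2}) give the following facts.
\begin{enumerate}
\item[(U1)] $U_\lambda$ does not depend on $\gamma$. The coefficient of $e^\lambda$ in $U_\lambda(\cdot,\Id)$ is $1$.
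\item[(U2)] $U_\lambda(z,v)=U_\lambda(z,\Id)$ if $v\lambda=\lambda$.
\item[(U3)] $\sum_wt_wU_\lambda(z,w)=p_\lambda P_\lambda(z)$ for a constant $p_\lambda$. By (U1) and positivity, $p_\lambda\ge1$.
\item[(U4)] If $\ell(s_iw)>\ell(w)$ then, with $t=t_{\alpha_i}$ and $y=e^{-\sprod{\alpha_i}{z}}$,
\[
\begin{pmatrix}U_\lambda(s_iz,w)\\U_\lambda(s_iz,s_iw)\end{pmatrix}
=\frac1{1-ty}\begin{pmatrix}1-t&t(1-y)\\1-y&(1-t)y\end{pmatrix}
\begin{pmatrix}U_\lambda(z,w)\\U_\lambda(z,s_iw)\end{pmatrix}.
\]
\end{enumerate}
The last one rewrites the formula $(1-y)\,t^{1/2}T_if=(1-ty)s_if-(1-t)f$ and the $s_i$-invariance of $f+t^{1/2}T_if$. Iterating it along a reduced word, we get matrices $A_w(z)$, independent of $\lambda$, such that $U_\lambda(wz)=A_w(z)U_\lambda(z)$. For bounded $\Re z$ they satisfy
\begin{equation}\label{eq:A}
|A_w(z)|\lesssim\prod_{\beta\in\Inv(w)}\Big(1+\frac{\eps}{|1-t_\beta e^{-\sprod{\beta}{z}}|}\Big).
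\end{equation}

\begin{lemma}\label{lem:weights}
We have $1-C\eps\le\theta_\beta\le t_\beta$. The weights of downward and upward folds are respectively
\[
\tau\,\frac{1-t_\beta}{1-q^j\theta_\beta}\qquad\text{and}\qquad\tau\,\frac{(1-t_\beta)q^j}{1-q^j\theta_\beta},
\]
where $\tau\in(0,1]$ does not depend on $j$ and $\tau\ge1-C\eps$. If the fold decreases the length by exactly one, then $\tau=1$.
\end{lemma}
\begin{proof}
The positive roots outside $\Inv(s_\beta)$ are permuted by $s_\beta$, so they do not contribute to $\theta_\beta$. On $\Inv(s_\beta)$ we have $\sprod{\alpha}{\beta^\vee}\ge1$. Thus $\theta_\beta\le(t_{s_\beta}t_\beta)^{1/2}\le t_\beta$. If $v\beta>0$, the deletion and strong exchange conditions give $t_vt_{s_\beta}\le t_{vs_\beta}\le t_vt_\beta$, with equality on the right when $\ell(vs_\beta)=\ell(v)+1$. This proves that $\tau\le1$ in both cases, as well as the last claim. The lower bounds hold because $\tau$ and $\theta_\beta$ are monomials of bounded degree in the $t_\alpha^{\pm1/2}$.
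\end{proof}

\section{The strategy}\label{sec:strategy}

\subsection{Example: rank one}
Let $\lambda=m\omega$ and $\zeta=\sprod{\alpha}{z}$. Then
\[
e^{-m\zeta/2}P_\lambda(z)=\sum_{j=0}^m\frac{d_jd_{m-j}}{d_m}\,e^{-j\zeta},\qquad
d_j=\frac{(t;q)_j}{(q;q)_j}\approx\min\{1+j,\eps^{-1}\}^{\kappa-1}.
\]
If $\zeta\ge0$, the terms with $j\le m/2$ make up at least half of the sum, and for them $d_{m-j}\approx d_m$. The exponential cuts the sum off at $j\approx1/\zeta$, which gives $\varphi(n)$ with $n=\min\{1+m,1/\|\zeta\|\}$. If $\zeta$ is imaginary, the cutoff has to come from cancellation. For $m\|\zeta\|$ large, $P_\lambda$ splits into two waves whose amplitudes are comparable to $|\bc(\pm z)|\approx\varphi(1/\|\zeta\|)$.

\subsection{General root system}
Each root has its own cutoff $n_\alpha$, and there is the additional scale $\eps^{-1}$. We use the freedom in (U1) to choose a different path for each of the two bounds.

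For the lower bound we increase all the coordinates $\lambda_i$ at unit speed, stopping each when it reaches its final value. At time $T$ all the walls being crossed have level $j\approx T$, and the directions which cost little form a parabolic subgroup. We follow the minimum of $U$ over this subgroup, and we insert a barrier function once $T>\eps^{-1}$.

For the upper bound we isolate the largest coordinate $n=\lambda_i$. As a function of $n$, $U_\lambda$ solves a $q$-difference system. This expresses it through the vectors $U^I_\lambda$ of a subsystem of rank $r-1$. We control this expansion at distance $\gtrsim1/n$ from finitely many families of hyperplanes, and we reach the remaining points by subharmonicity.

\section{Macdonald polynomials for reduced root systems}\label{sec:main}

\subsection{The majorant}
Set
\[
b(\mu,z)=e^{\Re\sprod{\mu}{z}}N(\mu,z),\qquad B(\lambda,z)=\sum_{w\in W}b(w\lambda,z).
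\]
Then $B$ is $W$-invariant in $z$. The functions $\varphi_\alpha$ are increasing, with $\varphi_\alpha(1)=1$ and $\varphi_\alpha(xn)\le x^C\varphi_\alpha(n)$ for $x\ge1$. Since $1/n_\alpha(\mu,z)$ is Lipschitz in $z$ and $\gtrsim1/(1+|\mu|)$, we have
\begin{equation}\label{eq:slow}
B(\lambda,z)\approx B(\lambda,z')\qquad\text{if }|z-z'|\lesssim(1+|\lambda|)^{-1}.
\end{equation}

\begin{lemma}\label{lem:absorb}
Let $\alpha\in R$. Suppose that $X=-\mu_\alpha\Re\sprod{\alpha}{z}\ge0$ and $\|\sprod{\alpha}{z}\|\le3|\Re\sprod{\alpha}{z}|$. Then, for every fixed $p\ge0$,
\[
(1+X)^p\,b(\mu,z)\lesssim b(s_\alpha\mu,z).
\]
\end{lemma}
\begin{proof}
By continuity we may assume that $s=1/\|\sprod{\alpha}{z}\|$ is finite. Write
\[
\varphi_\beta(n_\beta)=\varphi_\beta(\min\{n_\beta,s\})\cdot\frac{\varphi_\beta(\max\{n_\beta,s\})}{\varphi_\beta(s)}.
\]
As $s_\alpha\beta-\beta\in\ZZ\alpha$ and $\|\cdot\|$ is subadditive, $\min\{n_\beta(s_\alpha\mu,z),s\}\approx\min\{n_{s_\alpha\beta}(\mu,z),s\}$. Hence the products over $\beta$ of the first factors are comparable for $\mu$ and $s_\alpha\mu$. Next, $|n_\beta(\mu,z)-n_\beta(s_\alpha\mu,z)|\lesssim|\mu_\alpha|$, so the second factors change at most by a power of $1+C|\mu_\alpha|/s\lesssim1+X$. Thus $N(\mu,z)\lesssim(1+X)^CN(s_\alpha\mu,z)$. It remains to notice that $\Re\sprod{s_\alpha\mu}{z}=\Re\sprod{\mu}{z}+X$.
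\end{proof}

\begin{lemma}\label{lem:c}
Fix $\alpha\in R$ and drop it from the notation. Let $y=e^{-\zeta}$ with $\Re\zeta$ bounded, and let $d(\zeta)=\inf_{m\ge1}|1-q^my|$. Then
\[
\Big(1+\frac\eps{|1-ty|}\Big)\Big|\frac{(ty;q)_\infty}{(y;q)_\infty}\Big|
\lesssim\varphi\Big(\frac1{\|\zeta\|}\Big)\Big(1+\frac\eps{d(\zeta)}\Big)^C.
\]
If $\Re\zeta=0$, then $|(ty;q)_\infty/(y;q)_\infty|\approx\varphi(1/\|\zeta\|)$.
\end{lemma}
\begin{proof}
For $m\ge1$ let $x_m=\eps q^my/(1-q^my)$, so that
\[
\frac{1-tq^my}{1-q^my}=1+\kappa x_m,\qquad
\frac{1-q^{m+1}y}{1-q^my}=1+x_m,\qquad
\prod_{m\ge1}(1+x_m)=\frac1{1-qy}.
\]
We have $|x_m|\le\eps/\big|q^{-m}|y|^{-1}-1\big|$, and the gaps between the numbers $q^{-m}|y|^{-1}$ are $\gtrsim\eps$. Therefore $|x_m|>\frac12$ for a bounded number of indices. For these, $|1+\kappa x_m|$ and $|1+x_m|^{-1}$ are $\lesssim1+\eps/d(\zeta)$. For the other indices, $\sum|x_m|^2\lesssim1$ and $|1+\kappa x_m|\le|1+x_m|^\kappa e^{C|x_m|^2}$. Hence
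\[
\prod_{m\ge1}|1+\kappa x_m|\lesssim|1-qy|^{-\kappa}\big(1+\eps/d(\zeta)\big)^C.
\]
The remaining factor is $(|1-ty|+\eps)/|1-y|\lesssim1+\eps/\|\zeta\|$. The first claim follows, since
\[
\eps+\|\zeta\|\lesssim\big(1+\eps/d(\zeta)\big)|1-qy|
\qquad\text{and}\qquad
\varphi(1/\|\zeta\|)\approx(1+\eps/\|\zeta\|)(\eps+\|\zeta\|)^{-\kappa}.
\]
If $|y|=1$, then $|x_m|\le1$, while $|1+x_m|$ and $|1+\kappa x_m|$ are at least $\frac12$. Thus $\log|1+\kappa x_m|=\kappa\log|1+x_m|+O(|x_m|^2)$ for all $m\ge1$. As $|1-ty|\approx|1-qy|\approx\eps+\|\zeta\|$, we get the second claim.
\end{proof}

\subsection{Expansion along a fundamental weight}\label{sec:expansion}
Fix an index $i$. Let $I$ be its complement and $\omega=\omega_i$. Fix a dominant weight $\nu$ with $\nu_i=0$ and abbreviate $U_n=U_{\nu+n\omega}$. Appending the segment from $\nu+n\omega$ to $\nu+(n+1)\omega$ to the path in \eqref{eq:U}, we obtain
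\begin{equation}\label{eq:system}
U_{n+1}(z)=M(q^n)\,U_n(z),\qquad M(\xi)=\sum_{l\ge0}M_l\,\xi^l,
\end{equation}
where the matrices $M_l$ depend on $z$ but not on $n$. Indeed, the segment meets the walls with $\beta\in R^+\smallsetminus R_I$ and $j=n\omega_\beta+\nu_\beta+j'$, where $1\le j'\le\omega_\beta$. By Lemma \ref{lem:weights}, each weight is a power series in $\xi=q^n$ whose coefficients lie in $[0,K\eps]$ and have sum at most $1$. For upward folds it vanishes at $\xi=0$. Let $D$ be the diagonal matrix with entries $e^{\sprod{w\omega}{z}}$. We note three properties.
\begin{enumerate}
\item[(M1)] $M(q^n)$ is invertible, since each wall contributes $2\times2$ blocks with determinants $1-a_{\beta,j}(w)a_{\beta,j}(ws_\beta)>0$.
\item[(M2)] The entry $(w,v)$ of $M_0-D$ vanishes unless $w\omega>v\omega$ in the dominance order, since only downward folds contribute. In particular, the columns $v\in W_I$ of $M_0-D$ vanish.
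\item[(M3)] Let $\Re z$ be bounded. Then $|M_0-D|\lesssim\eps$, $|M_l|\lesssim\eps$ for $l\ge1$, and $\sum_l|M_l|\lesssim1$. For $l\ge1$, the $W_I\times W_I$ block of $M_l$ has norm $\lesssim\eps\min\{1,\eps l\}\approx\eps(1-q^l)$, since a single fold cannot lead from $W_I$ to $W_I$.
\end{enumerate}
Let $\Omega$ be the set of $z\in\fa_\CC$ such that $e^{\sprod{\mu-\mu'}{z}}\notin q^\ZZ$ for all distinct $\mu,\mu'\in W\omega$. It is open, connected and $W$-invariant. We extend vectors in $\CC^{W_I}$ by zero, and we put $\bc_I=\bc/\bc^I$, the part of the product $\bc$ over $R^+\smallsetminus R_I$.

\begin{lemma}\label{lem:expansion}
For $z\in\Omega$ there is a power series $\Psi(\xi,z)$, convergent for small $\xi$, such that
\begin{equation}\label{eq:Psi}
e^{\sprod{\omega}{z}}\Psi(q\xi,z)=M(\xi)\Psi(\xi,z),\qquad
\Psi(0,z)=\bc_I(z)\,U^I_\nu(z),
\end{equation}
and, for $n$ large enough,
\begin{equation}\label{eq:expansion}
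U_n(z)=\sum_{w\in W^I}e^{n\sprod{w\omega}{z}}A_w(w^{-1}z)\,\Psi(q^n,w^{-1}z).
\end{equation}
These identities hold away from the poles of $\bc_I$ and of the $A_w$.
\end{lemma}
\begin{proof}
By (M2), $M_0$ is diagonalizable for $z\in\Omega$, with eigenvalues $e^{\sprod{\mu}{z}}$, $\mu\in W\omega$. We look for $\Phi(\xi)=\Id+\sum_{m\ge1}\Phi_m\xi^m$ with $\Phi(q\xi)M_0=M(\xi)\Phi(\xi)$, that is,
\[
q^m\Phi_mM_0-M_0\Phi_m=\sum_{l=1}^mM_l\Phi_{m-l}.
\]
The operators on the left are invertible, and their inverses are bounded in $m$, locally uniformly on $\Omega$. So $\Phi$ exists and converges for small $\xi$. Then $U_n=\Phi(q^n)M_0^nv$ for large $n$, where $v$ is holomorphic on $\Omega$. Decomposing $v$ into eigenvectors $v_\mu$ gives
\[
U_n(z)=\sum_{\mu\in W\omega}e^{n\sprod{\mu}{z}}\Psi_\mu(q^n,z),\qquad\Psi_\mu=\Phi\,v_\mu.
\]
Such an expansion is unique, because the numbers $q^me^{\sprod{\mu}{z}}$ are distinct. Comparing it with $U_n(z)=A_w(w^{-1}z)U_n(w^{-1}z)$, we get \eqref{eq:expansion} and the first equation in \eqref{eq:Psi}, with $\Psi=\Psi_\omega$.

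By analytic continuation, it suffices to compute $\Psi(0,z)$ for $\Re z\in\fa_+$. The entries of $e^{-\omega}M(\xi)$ are polynomials in $y_1,\dots,y_r$. By (M2), the powers of $e^{-\omega}M_0$ converge locally uniformly on the open unit polydisc. Since $e^{-\omega}M(q^n)=e^{-\omega}M_0+O(q^n)$, the limit
\[
V_\nu=\lim_{n\to\infty}e^{-\nu-n\omega}U_{\nu+n\omega}
\]
also exists locally uniformly there. It is supported in $W_I$, and it equals $e^{-\nu}\Psi(0,\cdot)$ on $\Omega$. By (U1) and (U2), the entries of $V_0$ on $W_I$ are all equal to one function $f$ with $f=1$ at $y=0$.

To compute $V_\nu$, take the path which goes first to $n\omega$ and then to $n\omega+\nu$. Consider on its second part the folds with $\beta\notin R_I$. The weights of the upward ones tend to $0$, and the downward ones cannot start from a direction in $W_I$. For directions in $W_I$, the folds with $\beta\in R_I$ have the same weights as in the root system $R_I$. Hence $V_\nu=f\,e^{-\nu}U^I_\nu$. Using (U3) and comparing constant terms, we find that
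\[
\lim_{n\to\infty}e^{-\nu-n\omega}P_{\nu+n\omega}=f\,e^{-\nu}P^I_\nu.
\]
Finally let $\nu_j\to\infty$ for all $j\in I$. Lemma \ref{lem:limit} gives $\bc=f\,\bc^I$, so $f=\bc_I$.
\end{proof}

Let $\Sigma$ consist of the roots and of the nonzero differences of elements of $W\omega$. We call $z$ \emph{$\delta$-regular} if
\[
\dist(\Im\sprod{\sigma}{z},2\pi\ZZ)\ge\delta\qquad\text{for all }\sigma\in\Sigma.
\]
This condition is $W$-invariant. It implies that $z$ belongs to $\Omega$ and avoids the poles above.

\begin{lemma}\label{lem:series}
For every $C_0$ there is $C_1=C_1(R,K,C_0)\ge1$ with the following property. If $n\ge C_1$, $|\Re z|\le C_0$ and $z$ is $(C_1/n)$-regular, then \eqref{eq:expansion} holds and
\[
|\Psi(q^n,z)|\le2\,|\Psi(0,z)|.
\]
\end{lemma}
\begin{proof}
Let $z$ be $\delta$-regular with $\delta\le1$, and write $\Psi=\sum\psi_m\xi^m$. By \eqref{eq:Psi},
\begin{equation}\label{eq:recursion}
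\big(q^me^{\sprod{\omega}{z}}-M_0\big)\psi_m=\sum_{l=1}^mM_l\psi_{m-l}.
\end{equation}
Let $\psi_m'$ and $\psi_m''$ be the restrictions of $\psi_m$ to $W_I$ and to its complement, so that $\psi_0''=0$. Set $S_m=|\psi_0|+\dots+|\psi_m|$.

By (M2), the rows of \eqref{eq:recursion} outside $W_I$ form a triangular system for $\psi_m''$. Its diagonal entries $q^me^{\sprod{\omega}{z}}-e^{\sprod{w\omega}{z}}$ have modulus $\gtrsim\delta$, because the arguments of the two terms differ by at least $\delta$. Its other entries are $O(\eps)$. Thus (M3) yields
\[
|\psi_m''|\lesssim\vartheta S_{m-1},\qquad\text{where }\vartheta=\frac\eps\delta\Big(1+\frac\eps\delta\Big)^{|W|}\ge\eps.
\]
On $W_I$ the diagonal entries are $(q^m-1)e^{\sprod{\omega}{z}}$. They are small when $q$ is close to $1$, but the other terms of these rows contain the same factor. Indeed, (M3) gives $\eps+\sum_{l=1}^m|M_l|\lesssim1-q^m$, and so
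\[
(1-q^m)|\psi_m'|\lesssim\eps|\psi_m''|+\sum_{l=1}^m|M_l|\,|\psi''_{m-l}|+\eps(1-q^m)S_{m-1}
\lesssim(1-q^m)\,\vartheta S_{m-1}.
\]
Consequently $S_m\le(1+C\vartheta)S_{m-1}\le e^{C'\eps/\delta}S_{m-1}$, where $C'\ge1$ does not depend on $\delta$. Take $C_1=2C'$, $\delta=C_1/n$ and $\xi=e^{-\eps n}\ge q^n$. Then $S_m\le\xi^{-m/2}|\psi_0|$ and
\[
\sum_{m\ge0}|\psi_m|\xi^m=(1-\xi)\sum_{m\ge0}S_m\xi^m\le\frac{1-\xi}{1-\sqrt\xi}\,|\psi_0|\le2|\psi_0|.
\]
The same holds at the points $w^{-1}z$. Hence both sides of \eqref{eq:expansion} solve \eqref{eq:system} from the index $n$ onwards. They agree for large indices, so by (M1) they agree at $n$.
\end{proof}

\subsection{Sharp estimates}
We now carry out the plan of Section \ref{sec:strategy}, beginning with the lower bound.

\begin{lemma}\label{lem:lower}
For every dominant weight $\lambda$ and every $z\in\chamber$, we have $U_\lambda(z,\Id)\gtrsim b(\lambda,z)$.
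\end{lemma}
\begin{proof}
Take $\gamma(s)=\sum_i\min\{s,\lambda_i\}\,\omega_i$ for $0\le s\le T^*=\max_i\lambda_i$. For integers $T$ put $u_T(w)=e^{-\sprod{\gamma(T)}{z}}U_{\gamma(T)}(z,w)$, so that $u_0\equiv1$. For $1\le T\le T^*$ let
\[
I_T=\{i:\lambda_i<T\},\qquad J_T=\{i:\sprod{\alpha_i}{z}\le1/T\},\qquad
\mathcal R_T=R^+_{J_T}\smallsetminus R_{I_T}.
\]
The sets $J_T$ and $\mathcal R_T$ decrease with $T$. A positive root $\beta$ belongs to $\mathcal R_T$ exactly when $T\le T_\beta$, where
\[
T_\beta=\min\Big\{\max_i\lambda_i,\ \min_i\big\lfloor1/\sprod{\alpha_i}{z}\big\rfloor\Big\}
\]
and $i$ runs over the support of $\beta$. Notice that $1+T_\beta\approx n_\beta(\lambda,z)$.

Let $\eta_T=\sum_{i\in J_T}\sprod{\alpha_i}{z}$, so that $\sum_T\eta_T\le r$. If $w\in W_{J_T}$, then $\sprod{\gamma'-w\gamma'}{z}\le C\eta_T$. On the interval $(T-1,T]$ we keep only the foldings with no fold, or with a single fold whose root lies in $\mathcal R_T$. This gives, for $w\in W_{J_T}$,
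\begin{equation}\label{eq:step}
u_T(w)\ge e^{-C\eta_T}\Big\{u_{T-1}(w)+\sum_{\beta\in\mathcal R_T}\sum_ja_{\beta,j}(w)\,u_{T-1}(ws_\beta)\Big\}.
\end{equation}
Here $\gamma(T-1)_\beta<j\le\gamma(T)_\beta$. The inner sums are nonempty, they have a bounded number of terms, and $j\ge T$ in them. Set $L=\lfloor1/\eps\rfloor$.

\smallskip\noindent$\bullet$ \underline{Times $T\le L$.}
By Lemma \ref{lem:weights}, $a_{\beta,j}(w)\ge\kappa_\beta/j-C(j^{-2}+\eps)$ for folds of both kinds. Let $F_T$ be the minimum of $u_T$ over $W_{J_T}$, with $F_0=1$. Then \eqref{eq:step} implies
\[
\log F_T-\log F_{T-1}\ge\sum_{\beta\in\mathcal R_T}\sum_j\frac{\kappa_\beta}j-C(\eta_T+T^{-2}+\eps).
\]
The errors have a bounded sum over $T\le L$. Therefore
\begin{equation}\label{eq:stage1}
F_T\gtrsim\prod_{\beta\in R^+}\big(1+\min\{T_\beta,T\}\big)^{\kappa_\beta}\qquad\text{for }T\le\min\{L,T^*\}.
\end{equation}
This proves the lemma if $T^*\le L$.

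\smallskip\noindent$\bullet$ \underline{Times $T>L$.}
The sets $\mathcal W_T=\{w:\Inv(w)\subset\mathcal R_T\}$ decrease with $T$ and contain $\Id$. With $c=1/(K|R^+|)$, put
\[
\tilde u_T(w)=(c\eps T)^{\ell(w)}u_T(w),\qquad\tilde F_T=\min_{w\in\mathcal W_T}\tilde u_T(w).
\]
Then $\tilde F_L\gtrsim F_L$. The set $\mathcal W_T$ consists of the minimal representatives of $W_{J_T}/W_{J_T\cap I_T}$, and its longest element has length $|\mathcal R_T|$. If $w\in\mathcal W_T$ is not this element, then $ws_\beta\in\mathcal W_T$ and $\ell(ws_\beta)=\ell(w)+1$ for some $\beta\in\mathcal R_T$. For this root, $a_{\beta,j}(w)\ge1-t_\beta\ge\eps/K$ by Lemma \ref{lem:weights}. So \eqref{eq:step} gives
\[
\tilde u_T(w)\ge e^{-C\eta_T}\tilde F_{T-1}\times
\begin{cases}
\big(\frac T{T-1}\big)^{|\mathcal R_T|}&\text{if }\ell(w)=|\mathcal R_T|,\\[1ex]
1+\frac1{KcT}&\text{otherwise.}
\end{cases}
\]
In both cases the last factor is at least $1+|\mathcal R_T|/T$. Hence
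\[
u_{T^*}(\Id)\ge\tilde F_{T^*}\gtrsim F_L\prod_{L<T\le T^*}\Big(1+\frac{|\mathcal R_T|}T\Big)
\gtrsim F_L\prod_{\beta\in R^+}\max\{1,\eps T_\beta\}.
\]
We conclude by \eqref{eq:stage1}, since $\varphi_\beta(n)=\min\{n,\eps^{-1}\}^{\kappa_\beta}\max\{1,\eps n\}$.
\end{proof}

\begin{lemma}\label{lem:upper}
For every dominant weight $\lambda$ and every $z\in\fa_\CC$, we have $|U_\lambda(z)|\lesssim B(\lambda,z)$.
\end{lemma}
\begin{proof}
We use induction on the rank, the case $r=0$ being trivial. Choose $i$ such that $n=\lambda_i$ is maximal, and write $\lambda=\nu+n\omega$ as in Section \ref{sec:expansion}. Then $|\lambda|\approx n$. By \eqref{eq:U}, the quantity
\[
S=\sup_{z\in\fa_\CC}\frac{|U_\lambda(z)|}{B(\lambda,z)}
\]
is finite. As all the weights are at most $1$, it is bounded when $n$ is bounded, so we may assume that $n$ is large. Fix $C_0$ such that $|x|\le C_0-1$ whenever $0\le\sprod{\alpha_j}{x}\le1$ for all $j$. Let $\delta=C_1/n\le1$, with $C_1$ given by Lemma \ref{lem:series}.

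\smallskip\noindent$\bullet$ \underline{Regular points.}
Let $z$ be $\delta$-regular with $|\Re z|\le C_0$. By Lemmas \ref{lem:expansion} and \ref{lem:series},
\[
|U_\lambda(z)|\le2\sum_{w\in W^I}|A_w(w^{-1}z)|\,|\bc_I(w^{-1}z)|\,|U^I_\lambda(w^{-1}z)|.
\]
Fix $w\in W^I$ and put $z'=w^{-1}z$ and $\zeta_\beta=\sprod{\beta}{z'}$. If $\beta\in R^+\smallsetminus R_I$ and $v\in W_I$, then $(v\lambda)_\beta\ge n\ge1/\|\zeta_\beta\|$, so that $n_\beta(v\lambda,z')=1/\|\zeta_\beta\|$. Moreover $\Inv(w)\subset R^+\smallsetminus R_I$. By \eqref{eq:A}, Lemma \ref{lem:c} and the induction hypothesis, the term indexed by $w$ is therefore
\[
\lesssim\Theta\sum_{v\in W_I}b(v\lambda,z'),\qquad\text{where }
\Theta=\prod_{\beta\in R^+\smallsetminus R_I}\Big(1+\frac\eps{d(\zeta_\beta)}\Big)^C.
\]
We have $d(\zeta_\beta)\gtrsim\eps$ if $\Re\zeta_\beta\ge-\eps/2$, and also if $\dist(\Im\zeta_\beta,2\pi\ZZ)\ge\eps$. So $\Theta\lesssim1$ unless both conditions fail for some $\beta$. In that case $\|\zeta_\beta\|\le3|\Re\zeta_\beta|$ and $-(v\lambda)_\beta\Re\zeta_\beta\ge\eps n/2$. On the other hand, regularity gives $d\gtrsim\delta\ge1/n$ for all the roots, hence $\Theta\lesssim(1+\eps n)^C$. Lemma \ref{lem:absorb} then shows that $\Theta\,b(v\lambda,z')\lesssim b(s_\beta v\lambda,z')$. As $B(\lambda,z')=B(\lambda,z)$, we obtain $|U_\lambda(z)|\lesssim B(\lambda,z)$ in all cases.

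\smallskip\noindent$\bullet$ \underline{Points with $|\Re z|\le C_0-1$.}
Fix $\eta\in\fa$ with $|\sprod{\sigma}{\eta}|\ge1$ for all $\sigma\in\Sigma$, and consider the circle
\[
z_\phi=z+\frac{C_2}n\,e^{\rmi\phi}\eta,\qquad0\le\phi<2\pi.
\]
If $n$ is large in terms of $C_2$, then $|\Re z_\phi|\le C_0$, and each $\Im\sprod{\sigma}{z_\phi}$ comes within $\delta$ of at most one point of $2\pi\ZZ$. Thus $z_\phi$ is $\delta$-regular unless $\sin\phi$ lies in one of $|\Sigma|$ intervals of length $2C_1/C_2$. We fix $C_2$ so large that these $\phi$ form a set of measure at most $\pi$. On this set we use $|U_\lambda|\le SB$, and elsewhere we use the previous step. Since $\log|U_\lambda|$ is plurisubharmonic, \eqref{eq:slow} gives
\[
\log|U_\lambda(z)|\le\frac1{2\pi}\int_0^{2\pi}\log|U_\lambda(z_\phi)|\,d\phi
\le\log B(\lambda,z)+C+\tfrac12\log(1+S).
\]

\smallskip\noindent$\bullet$ \underline{Arbitrary points.}
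Assume that $\Re z\in\chamber$. The other chambers are handled in the same way, because only the location of the exponents of $U_\lambda$ is used. Let $J=\{j:\Re\sprod{\alpha_j}{z}\le1\}$. The entries of $e^{-\lambda}U_\lambda$ are polynomials in $y_1,\dots,y_r$. By the maximum principle in the variables $y_j$ with $j\notin J$, there is $z'$ such that
\[
\sprod{\alpha_j}{z'}=\sprod{\alpha_j}{z}\ \ (j\in J),\qquad
\Re\sprod{\alpha_j}{z'}=1\ \ (j\notin J),\qquad
|e^{-\lambda}U_\lambda|(z)\le|e^{-\lambda}U_\lambda|(z').
\]
For $\alpha\in R^+\smallsetminus R_J$ we have $\|\sprod{\alpha}{z}\|=\|\sprod{\alpha}{z'}\|=1\le\Re\sprod{\alpha}{z'}$. In particular $N(\mu,z)=N(\mu,z')$ for all $\mu$. If $\mu\in W\lambda$ and $\mu_\alpha<0$ for such a root, then $s_\alpha\mu>\mu$ and $b(\mu,z')\lesssim b(s_\alpha\mu,z')$ by Lemma \ref{lem:absorb}. After at most $|W|$ such steps we reach a weight $\mu$ with $\mu_\alpha\ge0$ on $R^+\smallsetminus R_J$. This set of roots is $W_J$-stable, so $\mu\in W_J\lambda$, and then $\sprod{\mu-\lambda}{z'}=\sprod{\mu-\lambda}{z}$. Hence
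\[
e^{-\Re\sprod{\lambda}{z'}}B(\lambda,z')\lesssim e^{-\Re\sprod{\lambda}{z}}B(\lambda,z).
\]
The previous step applies to $z'$. We conclude that $S\lesssim(1+S)^{1/2}$, that is, $S\lesssim1$.
\end{proof}

The two lemmas combine into our main result.

\begin{theorem}\label{thm:main}
Let $R$ be a reduced crystallographic root system and let $K\ge1$. For all $q,t_\alpha\in[0,1)$ satisfying \eqref{eq:K} and all dominant weights $\lambda$,
\begin{alignat}{2}
P_\lambda(z)&\approx e^{\sprod{\lambda}{z}}N(\lambda,z)
&&\text{for }z\in\chamber,\label{eq:real}\\
|P_\lambda(z)|&\lesssim\sum_{w\in W}e^{\Re\sprod{w\lambda}{z}}N(w\lambda,z)
\qquad&&\text{for }z\in\fa_\CC,\label{eq:complex}
\end{alignat}
where $N$ is defined in \eqref{eq:N}. The constants depend only on $R$ and $K$.
\end{theorem}
\begin{proof}
By continuity we may assume that $q>0$ and $t_\alpha>0$. If $\sprod{\alpha_j}{z}\ge1$ for all $j$, then $B(\lambda,z)\le|W|e^{\sprod{\lambda}{z}}$. Letting $z\to\infty$ in $\fa_+$, we deduce from (U3) and Lemma \ref{lem:upper} that $1\le p_\lambda\lesssim1$. Now \eqref{eq:complex} follows from Lemma \ref{lem:upper}, and the lower bound in \eqref{eq:real} from Lemma \ref{lem:lower}. For $z\in\chamber$, Lemma \ref{lem:absorb} gives $b(\mu,z)\lesssim b(s_j\mu,z)$ whenever $\mu_j<0$. Hence $B(\lambda,z)\lesssim b(\lambda,z)$, which completes the proof.
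\end{proof}

One consequence is a Bernstein type inequality: the orthonormal Macdonald functions are bounded, uniformly in $\lambda$ and $q$.

\begin{corollary}
For $z\in\rmi\fa$ we have $|P_\lambda(z)|^2\Delta(z)\lesssim1\le\int|P_\lambda|^2\Delta$, where the Haar measure of the compact torus has mass one.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:c}, $N(w\lambda,z)\le\prod_{\alpha>0}\varphi_\alpha(1/\|\sprod{\alpha}{z}\|)\approx|\bc(z)|$. The second inequality holds because $g_\lambda(0)=1$ in the proof of Lemma \ref{lem:limit}.
\end{proof}

\section{Hypergeometric functions and the Dunkl kernel}\label{sec:limits}

In this section $k>0$ is a fixed multiplicity function on $R$, and constants depend on $R$ and $k$. Let $\rho=\frac12\sum_{\alpha>0}k_\alpha\alpha$ and $\rho'=\frac12\sum_{\alpha>0}k_\alpha\alpha^\vee$. We denote by $F_\xi(x)$ the hypergeometric function in the notation of \cite{Op}, by $E(x,y)$ the Dunkl kernel, and by $J(x,y)$ the average of $E(x,wy)$ over $w\in W$. For $x\in\chamber$ and $\xi\in\fa_\CC$ set
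\[
G(x,\xi)=e^{\Re\sprod{\xi-\rho}{x}}\prod_{\alpha\in R^+}
\frac{(1+\sprod{\alpha}{x})^{k_\alpha}\,\big(1+(1+|\xi_\alpha|)\sprod{\alpha}{x}\big)^{1-k_\alpha}}{1+|\xi_\alpha|\sprod{\alpha}{x}}.
\]

\begin{corollary}\label{cor:HO}
For $x,y\in\chamber$ and $\xi\in\fa_\CC$,
\[
F_y(x)\approx G(x,y),\qquad|F_\xi(x)|\lesssim\sum_{w\in W}G(x,w\xi),\qquad
J(x,y)\approx e^{\sprod{x}{y}}\prod_{\alpha\in R^+}\big(1+\sprod{\alpha}{x}\sprod{\alpha}{y}\big)^{-k_\alpha}.
\]
\end{corollary}
\begin{proof}
We may assume that $x\in\fa_+$. Let $q=e^{-h}$ and $t_\alpha=t_{\alpha^\vee}=q^{k_\alpha}$, so that $\kappa_\alpha\to k_\alpha$ as $h\to0$. Let $P^\vee_\lambda$ be the Macdonald polynomials of $R^\vee$, and choose $\lambda=\lambda(h)$ with $h\lambda\to x$. By \eqref{eq:U} and (U3), the functions $f_h(\xi)=P^\vee_\lambda(h\xi)/P^\vee_\lambda(h\rho)$ are Laplace transforms of positive measures, with uniformly bounded supports and masses. For a dominant weight $\mu$ of $R$, the duality theorem \cite[\S5.3]{M2} gives
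\[
f_h(\mu+\rho)=\frac{P_\mu(h\lambda+h\rho')}{P_\mu(h\rho')}.
\]
As $h\to0$, this tends to the normalized Jacobi polynomial at $x$ (see \cite{M1}), which is $F_{\mu+\rho}(x)$. Any limit point of $f_h$ is entire and $O(e^{|x||\Re\xi|})$, and so is $\xi\mapsto F_\xi(x)$ by \cite{Op}. Carlson's theorem, applied in each coordinate, shows that $f_h(\xi)\to F_\xi(x)$.

Now apply Theorem \ref{thm:main} to the numerator and to the denominator of $f_h$. We have $\eps\,n_{\alpha^\vee}(\lambda,h\xi)\to\min\{\sprod{\alpha}{x},1/|\xi_\alpha|\}$ and $\eps^{\kappa}\varphi(n)\approx(\eps n)^\kappa(1+\eps n)^{1-\kappa}$. The powers of $\eps$ cancel in the quotient, and the first two estimates follow. The third one comes from the limit $J(x,y)=\lim_{s\to0}F_{y/s}(sx)$, see \cite{dJ}.
\end{proof}

The two-sided bounds in Corollary \ref{cor:HO} are those predicted in \cite{GS1,GS2}, here for reduced crystallographic root systems. We finally return to the Dunkl kernel itself. For $x,y\in\chamber$ let $\sigma_w=\sprod{x}{y-wy}\ge0$. Call two elements of $W$ adjacent if they differ by a reflection, and set
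\[
\Lambda_w=\max\prod_{j=1}^m\frac1{1+\sigma_{w_j}},
\]
where the maximum runs over all chains $\Id=w_0,w_1,\dots,w_m=w$ of successively adjacent elements.

\begin{corollary}
For every Weyl group $W$, every $w\in W$ and all $x,y\in\chamber$,
\[
E(x,wy)\approx\Lambda_w\,e^{\sprod{x}{y}}\prod_{\alpha\in R^+}\big(1+\sprod{\alpha}{x}\sprod{\alpha}{y}\big)^{-k_\alpha}.
\]
\end{corollary}
\begin{proof}
Let $|k|=\sum_{\alpha>0}k_\alpha$ and $f_w(s)=s^{|k|}e^{(1-s)\sprod{x}{y}}E(sx,wy)/J(x,y)>0$. The eigenvalue equation for $E$ reads
\[
f_w'=-\sigma_wf_w+\frac1s\sum_{\alpha\in R^+}k_\alpha f_{s_\alpha w},
\]
and Corollary \ref{cor:HO} gives $\sum_wf_w\approx1$ on $[\frac14,1]$. Put $p=|W||R^+|$ and $\tau=1/(4p)$. For $\frac14\le s\le1-\tau$, variation of constants yields
\[
\inf_{[s+\tau,1]}f_w\gtrsim\frac{\max_v\inf_{[s,1]}f_v}{1+\sigma_w},\qquad
\sup_{[s+\tau,1]}f_w\lesssim e^{-\tau\sigma_w}+\frac{\max_v\sup_{[s,1]}f_v}{1+\sigma_w},
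\]
where $v$ runs over the elements adjacent to $w$.

The second inequality shows that $f_v(\frac12)\lesssim(1+\sigma_v)^{-1}$ for all $v$. Hence some $v$ satisfies $f_v(\frac12)\gtrsim1$ and $\sigma_v\lesssim1$, and then $f_v\gtrsim1$ on $[\frac12,1]$. Apply the first inequality along a reduced word leading down from $v$ to $\Id$, on which $\sigma$ does not increase. Then apply it along an optimal chain without repetitions from $\Id$ to $w$. This gives $f_w(1)\gtrsim\Lambda_w$.

Conversely, reduced words show that $\Lambda_w\ge(1+\sigma_w)^{-|R^+|}\gtrsim e^{-\tau\sigma_w}$. Moreover $\Lambda_w\ge\Lambda_v/(1+\sigma_w)$ for adjacent $v$ and $w$. Iterating the second inequality $p$ times, we get
\[
f_w(1)\lesssim\Lambda_w+\max\prod_{j=1}^{p}\frac1{1+\sigma_{v_j}},
\]
where the maximum runs over chains $w=v_1,\dots,v_p$. Some element $v$ occurs at least $|R^+|$ times in such a chain. The factors from its first occurrence onwards multiply to at most $\Lambda_v$, so the whole product is at most $\Lambda_w$.
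\end{proof}

For $A_2$, $B_2$ and $G_2$ this is the estimate of \cite{AT}.

\end{document}
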